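\documentclass[a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Error bounds for degenerate Isaacs equations]{Weak residuals and error bounds for monotone approximations of degenerate Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monotone schemes for fully nonlinear second order equations converge to the viscosity solution, but the known rates require convexity, uniform ellipticity or a special structure. We prove a rate for general degenerate Isaacs equations with Lipschitz coefficients, stationary or time-dependent, in any dimension. The error is at most $C\exp(-c\sqrt{\log(1/h)})$, which is smaller than every power of $1/\log(1/h)$, although not algebraic in $h$. As in the analysis of weak physics informed neural networks for conservation laws, we measure the violation of the admissibility inequalities against a finite-dimensional family of test functions, and bound the error by this residual through a doubling of variables. The main step is a quantitative version of the Crandall--Ishii theorem of sums.
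\end{abstract}

\maketitle

\section{Introduction}
Value functions of zero-sum stochastic differential games \cite{FS} solve \emph{Isaacs equations}. In the stationary case these read $F(x,u,Du,D^2u)=0$, with
\begin{equation}\label{eq:isaacs}
F(x,s,p,X)=\inf_{\alpha}\sup_{\beta}\Big\{-\tfrac12\tr\big(\sigma^{\alpha\beta}(x)\sigma^{\alpha\beta}(x)^{\top}X\big)-b^{\alpha\beta}(x)\cdot p+c^{\alpha\beta}(x)s-f^{\alpha\beta}(x)\Big\}.
\end{equation}
In general $F$ is neither convex nor concave in $X$, the diffusion degenerates, and the solution is only H\"older continuous. Barles and Souganidis \cite{BS} showed that monotone, stable and consistent schemes converge to the viscosity solution. Their proof is by compactness and gives no rate.

Rates have since been obtained under additional hypotheses of three kinds.
\begin{itemize}
\item[i.)] \emph{Convexity.} For Bellman equations, Krylov \cite{K1,K2} and Barles and Jakobsen \cite{BJ1,BJ2} proved algebraic rates. They use convexity to produce smooth subsolutions by mollification.
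\item[ii.)] \emph{Uniform ellipticity.} Caffarelli and Souganidis \cite{CS} proved an algebraic rate without convexity, and Krylov \cite{K3} and Turanova \cite{T1,T2} extended it. These proofs rest on regularity theory, and their exponents depend on the ellipticity constants.
\item[iii.)] \emph{Special structure.} This covers first order equations \cite{CL}, equations in one space dimension \cite{J1}, obstacle problems for Bellman operators \cite{BMZ,J2}, and nonlocal equations without a second order part \cite{BCJ}.
\end{itemize}
Finding a rate for general degenerate Isaacs equations is a long-standing problem, see the discussions in \cite{J2,BCJ}. We know of no explicit rate in this generality. Our aim is to prove that the solution $w_h$ of a monotone and consistent scheme satisfies
\begin{equation}\label{eq:main}
\|w_h-u\|_{L^\infty}\le C\exp\big(-c\sqrt{\log(1/h)}\big),
\end{equation}
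with none of the above hypotheses (Corollaries \ref{cor:stat} and \ref{cor:par}).

We state our estimates in terms of a weak residual, as in the work of De Ryck, Mishra and Molinaro \cite{DMM} on weak physics informed neural networks (\emph{wPINNs}). They replace the pointwise residual of a conservation law by the largest violation of the Kruzhkov inequalities. They then show, by doubling the variables, that a finite-dimensional family of test functions of fixed width already controls the error. We do the same for viscosity inequalities. Our test functions are the quadratic polynomials that stay on one side of the approximation in a ball of fixed radius $r$. This family appears in the $\delta$-viscosity solutions of \cite{CS}. Monotone schemes have a small residual against it, so the task is to bound the error by this residual without any regularity theory.

For second order equations, the doubling of variables relies on the theorem of sums \cite{Jen,CI,CIL}. That theorem obtains its test functions from Alexandrov's theorem, with no control on the radius in which they work. Quantifying Alexandrov's theorem is expensive. For instance, the function $\sum_{k\le 1/\eta}\eta\,4^{-k}\cos(2^kx)$ has second derivative bounded by one, yet it oscillates with relative amplitude $\eta$ on $1/\eta$ dyadic scales. This route therefore leads to radii that are exponentially small in $1/\eta$, and to logarithmic rates.

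We avoid Alexandrov's theorem and obtain Hessians that are ordered up to $\eta$ on balls of radius $\exp(-C\log^2\eta)$ (Theorem \ref{thm:sums}). On Jensen's contact set in the doubled variables, the two functions satisfy a functional equation. A density increment argument finds a box in which this equation holds approximately at most points. The self-correction argument for low degree polynomials \cite{BLR,RS}, combined with Whitney's inequality, then produces the test functions.

\section{Weak residuals for Isaacs equations}
We write $B_r(x)$ for the closed ball and $|X|$ for the operator norm of a symmetric matrix.

\subsection{Isaacs equations}
Let $\Omega\subset\R^d$ be open and consider
\begin{equation}\label{eq:pde}
F(x,u,Du,D^2u)=0\quad\text{in }\Omega .
\end{equation}
We assume that $F$ is continuous, nonincreasing in $X$, and defined for all $x\in\R^d$. We also assume that there are $\gamma,K>0$ such that the following hold.
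\begin{itemize}
\item[(F1)] $F(x,s,p,X)-F(x,s',p,X)\ge\gamma(s-s')$ for $s\ge s'$.
\item[(F2)] $|F(x,s,p,X)-F(x,s,q,Y)|\le K(|p-q|+|X-Y|)$.
\item[(F3)] If $\lambda>0$ and $\xi\cdot X\xi-\zeta\cdot Y\zeta\le\lambda|\xi-\zeta|^2$ for all $\xi,\zeta\in\R^d$, then
\[
F(y,s,p,Y)-F(x,s,p,X)\le K\big(\lambda|x-y|^2+|x-y|(1+|s|+|p|)\big).
\]
\end{itemize}
We call \eqref{eq:isaacs} an \emph{Isaacs operator} if $\sigma^{\alpha\beta},b^{\alpha\beta},c^{\alpha\beta},f^{\alpha\beta}$ are bounded and Lipschitz, uniformly in $\alpha,\beta$, and $c^{\alpha\beta}\ge\gamma$. Isaacs operators satisfy (F1)--(F3). For (F3), take for $\xi$ and $\zeta$ corresponding columns of $\sigma^{\alpha\beta}(x)$ and $\sigma^{\alpha\beta}(y)$, and sum over the columns.

\begin{definition}
Let $\cG\subset\R^d$ be closed, $w:\cG\to\R$, $x\in\cG$ and $r>0$. We write $(p,X)\in J^+_rw(x)$ if
\[
w(x+a)\le w(x)+p\cdot a+\tfrac12a\cdot Xa\qquad\text{whenever } x+a\in\cG\text{ and }|a|\le r,
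\]
and we set $J^-_rw(x)=-J^+_r(-w)(x)$.
\end{definition}

A continuous function $u$ is a \emph{viscosity solution} of \eqref{eq:pde} if $\pm F(x,u(x),p,X)\le0$ for all $x\in\Omega$, $r>0$ and $(p,X)\in J^\pm_ru(x)$. For an Isaacs operator and $\Omega=\R^d$ there is a unique bounded viscosity solution, and it is globally $\nu$-H\"older continuous for some $\nu\in(0,1]$, see \cite{CIL,JK1}.

\subsection{Monotone schemes}
A scheme is an equation $S_h[w](x)=0$, $x\in\cG_h\cap\Omega$, for a function $w$ on a closed set $\cG_h\subset\overline\Omega$. The set $\cG_h$ may be a grid or a continuum. We assume that there are $K,\mathsf a>0$ and $m\in\mathbb N$ such that, with $r_h=Kh^{\mathsf a}$, the following hold at every $x\in\cG_h\cap\Omega$.
\begin{itemize}
\item[(S1)] \emph{Monotonicity.} If $\varphi(x)=\psi(x)$ and $\varphi\ge\psi$ on $\cG_h\cap B_{r_h}(x)$, then $S_h[\varphi](x)\le S_h[\psi](x)$.
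\item[(S2)] \emph{Consistency.} For smooth $\varphi$,
\[
|S_h[\varphi](x)-F(x,\varphi(x),D\varphi(x),D^2\varphi(x))|\le Kh^{\mathsf a}\big(1+\|\varphi\|_{C^m(B_{r_h}(x))}\big).
\]
\end{itemize}

\begin{remark}
Such schemes exist for every Isaacs operator. Let $\cG_h=h\mathbb Z^d$, let $\mathcal I$ be multilinear interpolation, and let $\sigma_i$ be the columns of $\sigma^{\alpha\beta}(x)$. The semi-Lagrangian scheme \cite{CF,DJ} is obtained from \eqref{eq:isaacs} by replacing $\tr(\sigma\sigma^\top D^2w)$ and $b\cdot Dw$ with
\[
\sum_i\frac{\mathcal Iw(x+\sqrt h\sigma_i)-2w(x)+\mathcal Iw(x-\sqrt h\sigma_i)}{h}\qquad\text{and}\qquad\frac{\mathcal Iw(x+hb)-w(x)}{h}.
\]
It satisfies (S1) and (S2) with $\mathsf a=1/2$ and $m=4$. For small $\tau>0$ the map $w\mapsto w-\tau S_h[w]$ is a contraction on $\ell^\infty$, so the scheme has a unique bounded solution, and $\|w_h\|_\infty\le\sup|f^{\alpha\beta}|/\gamma$.
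\end{remark}

\subsection{The weak residual}
For $0<r<1$ let $\Lambda_r=\exp(\sqrt{\log(1/r)})$. Note that $\Lambda_r$ grows more slowly than every power of $1/r$.

\begin{definition}
Let $\cG\subset\overline\Omega$ be closed and $w:\cG\to\R$. The \emph{weak residual} $\cR_r[w]$ is the smallest $\cR\in[0,\infty]$ such that
\[
\pm F(x,w(x),p,X)\le\cR\quad\text{for all }x\in\cG\cap\Omega\text{ and }(p,X)\in J_r^\pm w(x)\text{ with }|p|,|X|\le\Lambda_r .
\]
\end{definition}

Like the entropy residual of \cite{DMM}, it is a supremum over finitely many real parameters, and it involves no derivative of $w$.

\section{Error Analysis}
We first check that the residual is small for good approximations. We then prove the converse, which is the main part of the paper.

\subsection{Bounds on the Weak Residual}

\begin{lemma}\label{lem:scheme}
Assume \textup{(S1)} and \textup{(S2)}, and let $w_h$ be a bounded solution of the scheme. For small $h$ it holds that $\cR_{r_h}[w_h]\le C(1+\|w_h\|_\infty)h^{\mathsf a/2}$.
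\end{lemma}
\begin{proof}
Let $(p,X)\in J^+_{r_h}w_h(x)$ with $|p|,|X|\le\Lambda_{r_h}$, and let $P$ be the corresponding polynomial, with $P(x)=w_h(x)$. By (S1), $S_h[P](x)\le S_h[w_h](x)=0$. By (S2),
\[
F(x,w_h(x),p,X)\le Ch^{\mathsf a}(1+\|w_h\|_\infty+\Lambda_{r_h}),
\]
and $\Lambda_{r_h}\le h^{-\mathsf a/2}$ for small $h$. The case of $J^-_{r_h}$ is symmetric.
\end{proof}

The residual is also small for any uniform approximation of $u$, whether or not it comes from a scheme.

\begin{lemma}\label{lem:approx}
Let $F$ be an Isaacs operator, $\cG=\Omega=\R^d$, and let $u$ be the bounded $\nu$-H\"older solution. For small $r$ and any $w$ it holds that $\cR_r[w]\le C(r^{-2}\|w-u\|_\infty+r^{\nu/2})$.
\end{lemma}
\begin{proof}
We may assume that $0<\tau:=\|w-u\|_\infty<\infty$. Set $\kappa=8\tau/r^2$. Let $(p,X)\in J_r^+w(x)$ with $|p|,|X|\le\Lambda_r$, and let $P$ be the corresponding polynomial. The function $u-P-\frac\kappa2|\cdot-x|^2$ is at least $-\tau$ at $x$ and at most $-3\tau$ on $\partial B_r(x)$. It therefore has an interior maximum point $y$, where
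\[
F\big(y,u(y),p+(X+\kappa I)(y-x),X+\kappa I\big)\le0 .
\]
Since the coefficients are bounded and Lipschitz, $F(x,w(x),p,X)\le C(\kappa+r\Lambda_r+r^\nu)$. The case of $J^-_r$ is symmetric.
\end{proof}

\subsection{Doubling of Variables at a Fixed Scale}\label{sec:sums}
The following result replaces the theorem of sums. It makes no reference to an equation.

\begin{theorem}\label{thm:sums}
There is $C_*=C_*(d)$ with the following property. Let $U,V:\R^d\to\R$ be such that $U+\frac12|x|^2$ and $\frac12|x|^2-V$ are convex, $U\le V$ and $U(0)=V(0)$. Then $U$ and $V$ have a common gradient $p_0$ at $0$. For every $\eta\in(0,\frac12]$ there are $x,y\in B_\eta(0)$, $p,q\in B_{3\eta}(p_0)$ and a symmetric matrix $M$ such that
\[
(p,M+\eta I)\in J_r^+U(x),\qquad(q,M)\in J_r^-V(y),\qquad r=\exp(-C_*\log^2\eta),
\]
and $U(x)-V(y)\ge-2\eta|p_0|-\eta^2$.
\end{theorem}

\begin{proof}
We write $\sQ_n=[-n,n]^d$. The constants $c,C$ depend only on $d$.

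\emph{Step 1: Reductions.} There are $p_1,p_2$ such that
\[
p_1\cdot x-\tfrac12|x|^2\le U(x)-U(0)\le V(x)-V(0)\le p_2\cdot x+\tfrac12|x|^2 .
\]
Hence $p_1=p_2=:p_0$, and the last claim of the theorem holds for all $x,y\in B_\eta(0)$. After subtracting an affine function we may assume that $p_0=0$ and $|U|,|V|\le\frac12|x|^2$.

If $q$ is a supergradient of $V$ at $y$, then $V(y+a)\le V(y)+q\cdot a+\frac12|a|^2$ for all $a$. Taking $a$ opposite to $q$ with $|a|=|y|$ gives $|q|\le3|y|$. The same holds for subgradients of $U$. This gives the claim on $p$ and $q$. It also gives
\begin{equation}\label{eq:lip}
V(x+z)-V(x)\ge-3|x||z|-4|z|^2 .
\end{equation}
The hypotheses are invariant under $(U,V)\mapsto\tau^{-2}(U(\tau\cdot),V(\tau\cdot))$, and a factor $c\eta$ in $r$ can be absorbed in $C_*$. It therefore suffices to consider small $\eta$, to find $x,y\in\sQ_2$, and to allow $M+4\eta I$ in place of $M+\eta I$. We fix a small $\theta=\theta(d)>0$, to be chosen in Step 5, and assume that $\eta\le\theta$ is small enough depending on $d$ and $\theta$.

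\emph{Step 2: The contact set.} Let $\lambda=10/\eta$ and define on $\R^{2d}$
\[
G(x,z)=V(x+z)-U(x)+\eta|x|^2+\lambda|z|^2 .
\]
Then $G(0)=0$. By $U\le V$ and \eqref{eq:lip}, $G(x,z)\ge\frac\eta2(|x|^2+|z|^2)$. Moreover, $G$ is semiconcave, with $D^2G\le3\lambda I$.

Let $\Gamma$ be the convex envelope of $G$. Translating all points of a convex combination by $\pm a$ shows that $\Gamma$ inherits the semiconcavity of $G$. Hence $\Gamma\in C^{1,1}$ and $0\le D^2\Gamma\le3\lambda I$. Set $N=G-\Gamma\ge0$ and $\cC=\{N=0\}$. Since $N$ is nonnegative and $D^2N\le3\lambda I$,
\begin{equation}\label{eq:N}
0\le N\le\tfrac32\lambda\dist(\cdot,\cC)^2 .
\end{equation}
For $v\in\R^{2d}$ with $|v|\le\eta/2$, the function $G-v\cdot(x,z)$ attains its minimum in the unit ball, at a point of $\cC$ where $\nabla\Gamma=v$. As $\nabla\Gamma$ is $3\lambda$-Lipschitz, we obtain Jensen's bound
\begin{equation}\label{eq:jensen}
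|\cC\cap[-1,1]^{2d}|\ge c\eta^{4d}.
\end{equation}
With $\widetilde U=U-2\eta|x|^2$ and $\Phi=\Gamma+\eta|x|^2-\lambda|z|^2$, we have
\begin{equation}\label{eq:fe}
V(x+z)-\widetilde U(x)=\Phi(x,z)+N(x,z).
\end{equation}
Here $|D^2\Phi|\le C\lambda$, and $H:=D^2_x\Phi$ satisfies $2\eta I\le H\le4\lambda I$ almost everywhere.

\emph{Step 3: Choice of a cube.} Let $L=\lceil\eta^{-6}\rceil$. We apply Lemma \ref{lem:cube} to $\cC$ and $H$ in $[-1,1]^{2d}$. By \eqref{eq:jensen}, it gives a cube $Q$ of side
\begin{equation}\label{eq:R}
R\ge L^{-C\theta^{-2}\log(1/\eta)}\ge\exp(-C\theta^{-2}\log^2\eta)
\end{equation}
with the following properties. Divide $Q$ into cubes of side $R/L$, called its children. Let $D$ be the mean of $H$ over $Q$, and let $\overline H$ be equal, on each child, to the mean of $H$ over that child. Then all but a fraction $2\theta^2$ of the children meet $\cC$, and
\begin{equation}\label{eq:Hbar}
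\frac1{|Q|}\int_Q|D^{-1/2}\overline HD^{-1/2}-I|\le3d\theta .
\end{equation}
Set $\rho=\eta R$. By \eqref{eq:N}, $N\le\eta\rho^2$ on every child that meets $\cC$.

Let $\varrho_s$ be a standard even mollifier on $\R^{2d}$ of radius $s=R/\sqrt L\le\eta^3R$, and set $\Phi_s=\Phi*\varrho_s$. Then $\Phi_s$ is convex in $x$, and
\begin{equation}\label{eq:moll}
|\Phi-\Phi_s|\le C\lambda s^2\le C\eta^3\rho^2 .
\end{equation}
Denote by $tQ$ the cube concentric with $Q$ of side $tR$. The function $H-\overline H$ has mean zero on each child. So on $\frac34Q$ we have $|(H-\overline H)*\varrho_s|\le C\lambda R/(Ls)\le C\eta^2$. Since $D\ge2\eta I$ and $\eta\le\theta$, it follows from \eqref{eq:Hbar} that
\begin{equation}\label{eq:avg}
\frac1{|Q|}\int_{\frac34Q}\Big(|D^{-1/2}(D_x^2\Phi_s)D^{-1/2}-I|+\mathbf 1_{\{N>\eta\rho^2\}}\Big)\le C\theta .
\end{equation}

\emph{Step 4: Affine normalization.} Let $A=\rho D^{-1/2}$, so that $|A|\le\sqrt\eta R$. For $(x_0,z_0)\in\frac12Q$ and $\xi,\zeta\in\sQ_{41}$, the point $(x_0+A\xi,z_0+A\zeta)$ lies in $\frac34Q$. Let $\psi(\xi,\zeta)$ and $n(\xi,\zeta)$ be the values of $\rho^{-2}\Phi_s$ and $\rho^{-2}N$ at this point. Averaging over $(x_0,z_0)\in\frac12Q$ and using \eqref{eq:avg}, we can fix $(x_0,z_0)$ such that
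\[
\int_{\sQ_{41}}\int_{\sQ_{41}}\big(|D_\xi^2\psi-I|+\mathbf 1_{\{n>\eta\}}\big)\,d\xi\,d\zeta\le C\theta .
\]
Let $Z$ be the set of $\zeta\in\sQ_{40}$ for which the inner integral is at most $\sqrt\theta$. Then $|\sQ_{40}\setminus Z|\le C\sqrt\theta$. For $\zeta\in Z$, Lemma \ref{lem:convex} gives an affine function $\ell_\zeta$, depending measurably on $\zeta$, such that
\[
|\psi(\xi,\zeta)-\tfrac12|\xi|^2-\ell_\zeta(\xi)|\le C\theta^{1/(d+2)}\qquad\text{for all }\xi\in\sQ_{40}.
\]
Define
\[
f(\xi)=\rho^{-2}\widetilde U(x_0+A\xi)+\tfrac12|\xi|^2,\qquad g(\xi)=\rho^{-2}V(x_0+z_0+A\xi).
\]
By \eqref{eq:fe} and \eqref{eq:moll}, for all $\zeta\in Z$ and $\xi\in\sQ_{40}$,
\[
|g(\xi+\zeta)-f(\xi)-\ell_\zeta(\xi)-n(\xi,\zeta)|\le C\theta^{1/(d+2)} .
\]
For $\zeta\in Z$ we have $n(\cdot,\zeta)\ge0$ everywhere, and $n(\cdot,\zeta)\le\eta$ on $\sQ_{40}$ outside a set of measure $\sqrt\theta$.

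\emph{Step 5: The test functions.} We have shown that $f$ and $g$ satisfy the hypotheses of Lemma \ref{lem:rigid} with $\delta=C\theta^{1/(d+2)}$. We now choose $\theta=\theta(d)$ so small that this lemma applies. It gives a symmetric matrix $S$ and points $\xi_1,\xi_2\in B_{1/2}(0)$ with the following property. On balls of radius $\frac12$, the function $f$ is touched from above at $\xi_1$ by a polynomial with Hessian $S+\frac12I$, and $g$ is touched from below at $\xi_2$ by a polynomial with Hessian $S-\frac12I$. Set
\[
x=x_0+A\xi_1,\qquad y=x_0+z_0+A\xi_2,\qquad M=D^{1/2}(S-\tfrac12I)D^{1/2}.
\]
Then $x,y\in\sQ_2$. Since $f$ contains the term $\frac12|\xi|^2$, the same Hessian $M$ serves for $\widetilde U$ from above at $x$ and for $V$ from below at $y$. Both inequalities hold on translates of the ellipsoid $AB_{1/2}(0)$. As $D\le4\lambda I$, this ellipsoid contains the ball of radius $c\eta^{3/2}R$. We conclude by \eqref{eq:R} and $U=\widetilde U+2\eta|x|^2$.
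\end{proof}

\subsection{Bounds on the Error in terms of Residuals}
Fix $c_d\in(0,\frac16]$ with $72C_*c_d^2\le1$, and set
\[
\omega_r=\Lambda_r^{-c_d}=\exp\big(-c_d\sqrt{\log(1/r)}\big).
\]
The boundary values enter through
\[
\cB_r[w]=\sup\{|w(x)-u(x)|:\ x\in\cG,\ \dist(x,\partial\Omega)\le\omega_r\},
\]
which is zero if $\Omega=\R^d$.

\begin{theorem}\label{thm:stab}
Assume \textup{(F1)--(F3)}. Let $u$ be bounded and $\nu$-H\"older continuous on $\R^d$, and a viscosity solution of \eqref{eq:pde} in $\Omega$. There are $C,r_0>0$, depending only on $d,\gamma,K,\nu$ and $\|u\|_{C^{0,\nu}}$, with the following property. For every $r\le r_0$, every closed $\cG\subset\overline\Omega$ and every bounded continuous $w:\cG\to\R$,
\begin{equation}\label{eq:stab}
\sup_{\cG}|w-u|\le\max\big\{\gamma^{-1}\cR_r[w],\,\cB_r[w]\big\}+C\omega_r^{\nu}.
\end{equation}
\end{theorem}

\begin{proof}
The operator $-F(x,-s,-p,-X)$ also satisfies (F1)--(F3), so it suffices to bound $w-u$. Let $\eps=\omega_r^3$, $\kappa\in(0,\eps]$ and $\chi(x)=\kappa\sqrt{1+|x|^2}$. We use the sup- and inf-convolutions \cite{LL}
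\[
w^\eps(x)=\max_{x'\in\cG}\Big\{w(x')-\frac{|x-x'|^2}{2\eps}\Big\},\qquad u_\eps(y)=\min_{y'\in\R^d}\Big\{u(y')+\frac{|y-y'|^2}{2\eps}\Big\}.
\]
They satisfy $D^2w^\eps\ge-I/\eps$ and $D^2u_\eps\le I/\eps$. A minimizer $y'$ obeys $|y-y'|^2\le2\eps(u(y)-u(y'))$, and hence
\begin{equation}\label{eq:yy}
|y-y'|\le C\eps^{1/(2-\nu)} .
\end{equation}
In particular $|\nabla u_\eps|\le C\eps^{-1/2}$. Let $\mu$ be the maximum of $w^\eps-\chi-u_\eps$ over $\R^d$, attained at $\bar x$. Then $w-u\le\mu+\chi$ on $\cG$. Since we can let $\kappa\to0$, it is enough to bound $\mu$ by the right-hand side of \eqref{eq:stab}.

We apply Theorem \ref{thm:sums}, centered at $\bar x$, with
\[
U=\tfrac\eps2(w^\eps-\chi-\mu),\qquad V=\tfrac\eps2u_\eps,\qquad\eta=\eps^2 .
\]
The radius it provides is $r^{36C_*c_d^2}\ge\sqrt r\ge2r$. Using $|\nabla\chi|,|D^2\chi|\le\eps$, we find points $x,y$ and
\[
(p,X_0)\in J^+_{2r}w^\eps(x),\qquad(q,Y_0)\in J^-_{2r}u_\eps(y)
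\]
such that
\begin{equation}\label{eq:data}
X_0=Y_0+3\eps I,\quad|x-y|\le2\eps^2,\quad|p-q|\le C\eps,\quad w^\eps(x)-u_\eps(y)\ge\mu-C\eps .
\end{equation}
Necessarily $X_0\ge-I/\eps$ and $Y_0\le I/\eps$.

Let $x'$ and $y'$ be optimal in the definitions of $w^\eps(x)$ and $u_\eps(y)$. Then $p=(x'-x)/\eps$ and $q=(y-y')/\eps$. By \eqref{eq:yy} and \eqref{eq:data},
\begin{equation}\label{eq:xy}
|x'-y'|+\eps|p|+\eps|q|\le C\eps^{1/(2-\nu)},\qquad w(x')-u(y')\ge\mu-C\eps .
\end{equation}
For small $r$ this gives $|x'-y'|\le\omega_r$. If $\dist(x',\partial\Omega)\le\omega_r$, then $\mu\le\cB_r[w]+C\omega_r^\nu$ and we are done. We are also done if $w(x')\le u(y')$. So assume that $x',y'\in\Omega$ and $w(x')>u(y')$.

Next, we move the test functions to $x'$ and $y'$. If $x'+\xi\in\cG$ and $|a|\le2r$, then
\begin{equation}\label{eq:move}
\begin{split}
w(x'+\xi)&\le w^\eps(x+a)+\frac{|x'+\xi-x-a|^2}{2\eps}\\
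&\le w(x')+p\cdot\xi+\tfrac12a\cdot X_0a+\frac{|\xi-a|^2}{2\eps}.
\end{split}
\end{equation}
Define $X=X_0(I+\frac\eps2X_0)^{-1}$ and $Y=Y_0(I-\frac\eps2Y_0)^{-1}$. Equivalently,
\begin{equation}\label{eq:XY}
\xi\cdot X\xi=\min_a\Big\{a\cdot X_0a+\frac2\eps|\xi-a|^2\Big\},\qquad\zeta\cdot Y\zeta=\max_a\Big\{a\cdot Y_0a-\frac2\eps|\zeta-a|^2\Big\}.
\end{equation}
The minimum is attained at $a=(I+\frac\eps2X_0)^{-1}\xi$, which satisfies $|a|\le2|\xi|$. Inserting this $a$ in \eqref{eq:move} gives $(p,X)\in J_r^+w(x')$. In the same way, $(q,Y)\in J_r^-u(y')$. Moreover $|p|,|X|\le2/\eps\le\eps^{-2}\le\Lambda_r$ for small $r$. Therefore
\[
F(x',w(x'),p,X)\le\cR_r[w],\qquad F(y',u(y'),q,Y)\ge0 .
\]
Choosing $a=(\xi+\zeta)/2$ in \eqref{eq:XY} shows that
\[
\xi\cdot(X-2\eps I)\xi-\zeta\cdot(Y+2\eps I)\zeta\le\frac1\eps|\xi-\zeta|^2 .
\]
We can now use (F1), and then (F2) and (F3), to obtain
\[
\begin{split}
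\gamma\big(w(x')-u(y')\big)&\le\cR_r[w]+F(y',u(y'),q,Y)-F(x',u(y'),p,X)\\
&\le\cR_r[w]+C\Big(\eps+\frac{|x'-y'|^2}{\eps}+|x'-y'|(1+|q|)\Big).
\end{split}
\]
By \eqref{eq:xy}, the last term is at most $C\eps^{\nu/(2-\nu)}\le C\omega_r^\nu$, and the bound on $\mu$ follows.
\end{proof}

\subsection{Convergence Rates for Monotone Schemes}

\begin{corollary}\label{cor:stat}
Let $F$ be an Isaacs operator and let $u$ be the bounded solution of \eqref{eq:pde} in $\R^d$, with H\"older exponent $\nu$. Let $w_h$ be continuous, uniformly bounded solutions of a scheme that satisfies \textup{(S1)} and \textup{(S2)}. Then \eqref{eq:main} holds on $\cG_h$ for small $h$, with $c=\nu c_d\sqrt{\mathsf a}/2$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:stab} with $r=r_h$, and use Lemma \ref{lem:scheme}.
\end{proof}

Since no ellipticity is needed, time can be treated as one more space variable. Consider
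\begin{equation}\label{eq:par}
u_t+F(t,x,u,Du,D^2u)=0\quad\text{in }\Omega=(0,\infty)\times\R^d,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $F$ has the form \eqref{eq:isaacs} with $c^{\alpha\beta}\ge0$. The coefficients are uniformly bounded and Lipschitz in $(t,x)$, and $u_0$ is bounded and Lipschitz. Then \eqref{eq:par} has a unique viscosity solution that is bounded on bounded time intervals. For large $\lambda$, the function $e^{-\lambda t}u$ is bounded and $\frac12$-H\"older continuous on $\overline\Omega$, see \cite{FS,JK2}.

\begin{corollary}\label{cor:par}
Let $S_h$ satisfy \textup{(S1)} and \textup{(S2)} in the variables $(t,x)$, for the operator in \eqref{eq:par}. Let $w_h$ be continuous solutions of the scheme with $|w_h|\le Ke^{Kt}$ and $w_h=u_0$ on $\cG_h\cap\{t=0\}$. Then, for every $T>0$ and small $h$,
\[
\sup_{\cG_h\cap\{t\le T\}}|w_h-u|\le C_T\exp\big(-c\sqrt{\log(1/h)}\big),\qquad c=c(d,\mathsf a)>0 .
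\]
\end{corollary}
\begin{proof}
Fix $\lambda\ge\max\{1,K\}$ large, and set $\hat u=e^{-\lambda t}u$ and $\hat w=e^{-\lambda t}w_h$. Then $\hat u$ solves a stationary equation in $\Omega\subset\R^{1+d}$. Its operator $\hat F$ is an Isaacs operator, with drift $(-1,b^{\alpha\beta})$, zeroth order coefficient $c^{\alpha\beta}+\lambda$ and source $e^{-\lambda t}f^{\alpha\beta}$. We extend $\hat u$ and the coefficients to $t<0$ by their values at $t=0$. The function $\hat w$ is bounded, and it solves the scheme $\varphi\mapsto e^{-\lambda t}S_h[e^{\lambda t}\varphi]$. This scheme satisfies (S1) and (S2) for $\hat F$, with a larger $K$. By Lemma \ref{lem:scheme} and Theorem \ref{thm:stab} in dimension $d+1$, it remains to bound $\cB_{r_h}[\hat w]$.

Let $\delta=\omega_{r_h}^{1/2}$, and let $u_0^\delta$ be a mollification of $u_0$ at scale $\delta$. For $\kappa\in(0,1]$ set
\[
\varphi(t,x)=u_0^\delta(x)+C_1t/\delta+\kappa\sqrt{1+|x|^2}.
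\]
The function $\hat w-\varphi$ attains its maximum over $\cG_h$. Suppose that this happens at a point with $t>0$. Then $\varphi$ plus a constant touches $\hat w$ from above at that point. By (S1) and (S2), the value of $\hat F$ on this test function is at most $C(1+C_1)h^{\mathsf a}\delta^{-m}$, which tends to zero with $h$. On the other hand, $|D^2u_0^\delta|\le C/\delta$, so this value is at least $(C_1-C)/\delta$. For a large fixed $C_1$ and small $h$, this is a contradiction.

Hence the maximum is attained at $t=0$, and it is at most $C\delta$. Letting $\kappa\to0$, we get $\hat w\le u_0+C\delta$ for $t\le\delta^2$. The lower bound is symmetric, and $|\hat u-u_0|\le C\delta$ for $t\le\delta^2$. Thus $\cB_{r_h}[\hat w]\le C\omega_{r_h}^{1/2}$.
\end{proof}

\section{Discussion}
We have given a residual-based analysis, analogous to that of \cite{DMM} for entropy solutions, of viscosity solutions of second order equations. The outcome is as follows.
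\begin{itemize}
\item The error of any bounded continuous approximation is controlled by its weak residual and its boundary error (Theorem \ref{thm:stab}). The constants do not depend on the approximation.
\item Monotone schemes for degenerate Isaacs equations converge at the explicit rate \eqref{eq:main}, with no convexity assumption and in every dimension.
\item On $\R^d$, Lemma \ref{lem:approx} and Theorem \ref{thm:stab} show that $\cR_r$ is small for sufficiently accurate approximations, and only for accurate ones. It can thus serve as a min-max loss for neural networks. We have not studied the resulting training problem.
\end{itemize}
The results have the following limitations.
\begin{itemize}
\item The rate is not algebraic. It does not improve the known bounds for convex or uniformly elliptic equations, and we do not claim that it is sharp. The loss occurs in \eqref{eq:R}, where each of $O(\log(1/\eta))$ steps reduces the scale by a power of $\eta$. We do not know whether Theorem \ref{thm:sums} holds with $r=\eta^C$, which would give an algebraic rate.
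\item On general domains, Theorem \ref{thm:stab} reduces the problem to the error in a thin boundary strip. Bounding that error requires barriers adapted to the domain, which we have constructed only for the Cauchy problem.
\end{itemize}

\appendix
\section{Auxiliary results for Section \ref{sec:sums}}
In this appendix, $C$ and $\delta_0$ depend only on $d$.

\subsection{Choice of the cube}
Fix an integer $L\ge2$. The \emph{children} of a cube in $\R^{2d}$ are its $L^{2d}$ congruent subcubes. We write $H_Q$ for the mean of $H$ over $Q$. The following lemma is a density increment argument of the kind used in additive combinatorics, with a determinant weight.

\begin{lemma}\label{lem:cube}
Let $Q_0\subset\R^{2d}$ be a cube and let $\cC$ be measurable, with $|\cC\cap Q_0|\ge m_0|Q_0|>0$. Let $H$ be a measurable field of symmetric $d\times d$ matrices with $0<\lambda_-I\le H\le\lambda_+I$, and let $\theta\in(0,1)$. Then $Q_0$ has a descendant $Q$, of generation at most $2\theta^{-2}\log\big(m_0^{-1}\sqrt{\lambda_+/\lambda_-}\big)$, such that
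\begin{itemize}
\item[(i)] all but a fraction $2\theta^2$ of the children of $Q$ meet $\cC$;
\item[(ii)] the mean of $|H_Q^{-1/2}H_{Q'}H_Q^{-1/2}-I|$ over the children $Q'$ of $Q$ is at most $3d\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $m(Q)=|\cC\cap Q|/|Q|$ and $\Pi(Q)=m(Q)(\det H_Q)^{-1/(2d)}$. Starting from $Q_0$, we pass from $Q$ to a child $Q'$ with $\Pi(Q')>(1+\theta^2)\Pi(Q)$ as long as there is one. Since $\Pi(Q_0)\ge m_0\lambda_+^{-1/2}$ and $\Pi\le\lambda_-^{-1/2}$, we stop at a cube $Q$ within the stated number of generations.

Let $\E$ denote the mean over the children $Q'$ of $Q$. Set $m'=m(Q')/m(Q)$ and $D'=H_Q^{-1/2}H_{Q'}H_Q^{-1/2}$, and let $\lambda_i$ be the eigenvalues of $D'$. Then
\[
\E m'=1,\qquad\E D'=I,\qquad m'\le(1+\theta^2)(\det D')^{1/(2d)} .
\]
The inequality of arithmetic and geometric means gives $\E(\det D')^{1/d}\le1$. If $\pi$ is the fraction of children with $m'>0$, the Cauchy--Schwarz inequality yields $1\le(1+\theta^2)\sqrt\pi$. This proves (i). The inequality of the means also gives
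\[
(\det D')^{1/(2d)}\le\frac1d\sum_i\sqrt{\lambda_i}=\frac1{2d}\sum_i\Big(1+\lambda_i-(\sqrt{\lambda_i}-1)^2\Big).
\]
Taking the mean, we find $\E\sum_i(\sqrt{\lambda_i}-1)^2\le2d\theta^2$. Since $\E\sum_i(\sqrt{\lambda_i}+1)^2\le4d$, it follows that $\E\sum_i|\lambda_i-1|\le\sqrt8\,d\theta$. This proves (ii).
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\psi$ be smooth and convex on $\sQ_{41}$, with $\|D^2\psi-I\|_{L^1(\sQ_{41})}\le\delta\le1$. Let $\ell$ be the affine function for which $e=\psi-\frac12|\xi|^2-\ell$ and $\nabla e$ have mean zero on $\sQ_{41}$. Then $|e|\le C\delta^{2/(d+2)}$ on $\sQ_{40}$.
\end{lemma}
\begin{proof}
Poincar\'e's inequality, applied twice, gives $\|e\|_{L^1}\le C\delta$. For $\xi\in\sQ_{40}$ and $|a|\le t\le\frac12$, the convexity of $e+\frac12|\xi|^2$ gives
\[
2e(\xi+a)-e(\xi+2a)-t^2\le e(\xi)\le\tfrac12\big(e(\xi+a)+e(\xi-a)+t^2\big).
\]
Averaging over $a\in B_t(0)$ yields $|e(\xi)|\le Ct^{-d}\delta+t^2$. Take $t=\frac12\delta^{1/(d+2)}$.
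\end{proof}

\subsection{Stability of a functional equation}
Let $\Delta_kg(y)=g(y)-g(y+k)$, so that
\[
\Delta_k^3g(y)=g(y)-3g(y+k)+3g(y+2k)-g(y+3k).
\]
We use \emph{Whitney's inequality} \cite{Bru,DL} in the following form. Suppose that $g$ is bounded and measurable on a cube $\sQ$, and that $|\Delta_k^3g(y)|\le\delta$ whenever $y,y+3k\in\sQ$. Then there is a polynomial $P$ of total degree at most two with $|g-P|\le C\delta$ almost everywhere in $\sQ$.

The next lemma allows an exceptional set. Its proof adapts the self-correction argument of \cite{BLR,RS} to a bounded domain.

\begin{lemma}\label{lem:correct}
Let $g$ be continuous on $\R^d$ and $\delta\le\delta_0$. Assume that $|\Delta^3_kg(y)|\le\delta$ for all $(y,k)\in\sQ_{15}\times\sQ_{15}$ outside a set of measure $\delta$. Then there is a polynomial $P$ of degree at most two with $|g-P|\le C\delta$ on $\sQ_3$ outside a set of measure $C\delta$.
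\end{lemma}
\begin{proof}
For random variables we write $\mathsf X\approx\mathsf Y$ if $|\mathsf X-\mathsf Y|\le C\delta$ with probability at least $1-C\delta$. By assumption, $\Delta_k^3g(y)\approx0$ whenever $(y,k)$ is a random point of $\sQ_{15}\times\sQ_{15}$ with density bounded by $C$. Let $(b_1,b_2,b_3)=(3,-3,1)$ and set
\[
\pi(y,k)=\sum_{j=1}^3b_jg(y+jk)=g(y)-\Delta_k^3g(y).
\]

Fix $y\in\sQ_3$, and let $k,k'$ be independent and uniform in $\sQ_4$. For $i=1,2,3$ the pair $(y+ik,k')$ has bounded density in $\sQ_{15}\times\sQ_{15}$. Hence
\[
\pi(y,k)\approx\sum_ib_i\pi(y+ik,k')=\sum_{i,j}b_ib_jg(y+ik+jk').
\]
The right-hand side is symmetric in $k$ and $k'$, so $\pi(y,k)\approx\pi(y,k')$. Let $\tilde g(y)$ be the smallest median of $\pi(y,k)$. The function $\tilde g$ is bounded and measurable, and
\begin{equation}\label{eq:median}
\pi(y,k)\approx\tilde g(y)\qquad\text{for every }y\in\sQ_3 .
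\end{equation}
This remains true for any random $k\in\sQ_4$ with density bounded by $C$.

Now fix $y$ and $v$ with $y,y+3v\in\sQ_3$, and let $k,k'$ be independent and uniform in $\sQ_1$. By \eqref{eq:median},
\[
\Delta_v^3\tilde g(y)\approx\sum_{i=0}^3(-1)^i\binom3i\pi(y+iv,k+ik')=\sum_{j=1}^3b_j\,\Delta^3_{v+jk'}g(y+jk)\approx0 .
\]
The last step holds because $(y+jk,v+jk')$ has bounded density in $\sQ_6\times\sQ_5$. The left-hand side is not random, so $|\Delta_v^3\tilde g(y)|\le C\delta$ if $\delta_0$ is small. Whitney's inequality gives $P$ with $|\tilde g-P|\le C\delta$ almost everywhere in $\sQ_3$. Finally, for $(y,k)$ uniform in $\sQ_3\times\sQ_4$ we have $g(y)\approx\pi(y,k)\approx\tilde g(y)$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $f,g$ be continuous on $\R^d$, let $\delta\le\delta_0$, and let $Z\subset\sQ_{40}$ be measurable with $|\sQ_{40}\setminus Z|\le\delta$. Assume that for each $\zeta\in Z$ there is an affine function $\ell_\zeta$, depending measurably on $\zeta$, such that $e(\xi,\zeta)=g(\xi+\zeta)-f(\xi)-\ell_\zeta(\xi)$ satisfies
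\begin{itemize}
\item[(a)] $e(\xi,\zeta)\ge-\delta$ for all $\xi\in\sQ_{40}$;
\item[(b)] $e(\xi,\zeta)\le\delta$ for all $\xi\in\sQ_{40}$ outside a set of measure $\delta$.
\end{itemize}
Then there are a symmetric matrix $S$, points $\xi_1,\xi_2\in B_{1/2}(0)$ and vectors $p,q$ such that
\[
(p,S+\tfrac12I)\in J_{1/2}^+f(\xi_1),\qquad(q,S-\tfrac12I)\in J^-_{1/2}g(\xi_2).
\]
\end{lemma}
\begin{proof}
Let $(y,k,\xi)$ be uniform in $\sQ_{15}\times\sQ_{15}\times\sQ_1$. For $i\in\{0,1,2\}$ and $j\in\{0,1\}$, the point $(\xi+ik,y-\xi+jk)$ has bounded density in $\sQ_{40}\times\sQ_{40}$. So with probability at least $1-C\delta$, the function $e$ is defined at these six points and bounded there by $\delta$. Second differences in $i$ remove the affine functions and give
\[
|\Delta_k^2g(y+jk)-\Delta_k^2f(\xi)|\le4\delta,\qquad j=0,1 .
\]
Hence $|\Delta_k^3g(y)|\le8\delta$ with probability at least $1-C\delta$. By Lemma \ref{lem:correct}, there is a polynomial $P$ of degree at most two such that $|g-P|\le C\delta$ on $\sQ_3\setminus E$, where $|E|\le C\delta$. Let $S=D^2P$.

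For $\zeta\in Z\cap\sQ_1$ set $P_\zeta(\xi)=P(\xi+\zeta)-\ell_\zeta(\xi)$. By (a) and (b), $|f-P_\zeta|\le C\delta$ on $\sQ_2$ outside a set of measure $C\delta$. Fix one of these polynomials and call it $P_*$, and let $E_*\subset\sQ_2$ be its exceptional set. Each difference $P_\zeta-P_*$ is affine, and it is bounded by $C\delta$ on at least half of $\sQ_2$. It is therefore bounded by $C\delta$ on all of $\sQ_2$, with a larger $C$.

We now use that (a) has no exceptional set. Given any $\xi\in\sQ_1$, choose $\zeta\in Z\cap\sQ_1$ with $\xi+\zeta\notin E$. Then
\[
f(\xi)\le g(\xi+\zeta)-\ell_\zeta(\xi)+\delta\le P_\zeta(\xi)+C\delta\le P_*(\xi)+C\delta .
\]
Given any $y\in\sQ_1$, choose $\zeta\in Z\cap\sQ_1$ with $y-\zeta\notin E_*$. Then
\[
g(y)\ge f(y-\zeta)+\ell_\zeta(y-\zeta)-\delta\ge P_\zeta(y-\zeta)+\ell_\zeta(y-\zeta)-C\delta=P(y)-C\delta .
\]
Consider $f-P_*-\frac14|\xi|^2$ on $\sQ_1$. It is at most $C\delta-\frac1{16}$ where $|\xi|\ge\frac12$. It is at least $-C\delta-\frac1{64}$ on the nonempty set $B_{1/4}(0)\setminus E_*$. For small $\delta_0$, its maximum over $\sQ_1$ is thus attained at a point $\xi_1$ with $|\xi_1|<\frac12$. Since $B_{1/2}(\xi_1)\subset\sQ_1$ and $D^2P_*=S$, this proves the claim for $f$. The claim for $g$ follows in the same way by minimizing $g-P+\frac14|\xi|^2$.
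\end{proof}

\end{document}
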